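\documentclass[11pt,a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}
\def\eps{\varepsilon}\def\G{\mathcal G}\def\LL{\mathcal L}
\def\ttau{\widehat\tau}\def\bpsi{\overline\psi}\def\one{\mathbf 1}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\cp}{cap}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title{On erased loops and anomalous decay in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Give a nearest neighbor walk on $\Z^3$ the weight $\lambda$ for each loop removed by chronological loop erasure. This model interpolates between the simple random walk and the self-avoiding walk, and it represents the $O(n)$ cycle gas with $n=-2\lambda$. We prove that for all $\lambda\ne1$ close to $1$ its critical behavior is not mean-field: the critical two-point function decays as $|x|^{-1-\eta}$, with $\eta$ between two positive multiples of $1-\lambda$. The proof is a renormalization argument built on the decomposition of a walk into a simple path and a soup of loops.
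\end{abstract}

\section{Introduction}

What becomes of a random walk when it has to pay for its loops? Let $\mathfrak n(\omega)$ be the number of loops removed from a nearest neighbor walk $\omega$ by chronological loop erasure. The \emph{loop-weighted walk} of Helmuth \cite{H} gives $\omega$ the weight $\lambda^{\mathfrak n(\omega)}$. It is the self-avoiding walk if $\lambda=0$ and the simple random walk if $\lambda=1$. Its two-point function on $\Z^3$ is
\[
G_{\lambda,z}(x)=\sum_{\omega:0\to x}z^{|\omega|}\lambda^{\mathfrak n(\omega)},
\]
and its critical point $z_c(\lambda)$ is the radius of convergence of $\sum_xG_{\lambda,z}(x)$. Helmuth showed that this is the two-point function of the $O(n)$ cycle gas with $n=-2\lambda$, and that the model is mean-field in high dimensions.

In three dimensions, the $O(n)$ model is expected to be governed by the Wilson--Fisher fixed point \cite{WF}, where the two-point function decays with an exponent $1+\eta\neq1$. The value $n=-2$ is exceptional. There the field is free \cite{BT,F}, and the model describes the loop erased random walk \cite{WiF,HS}. Rigorous renormalization group constructions are available for long-range models just below their upper critical dimension \cite{Sl,GMR}, but in that regime the two-point function keeps its Gaussian exponent \cite{LSW}.

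The geometry at $\lambda=1$ is by now well understood. Kozma \cite{K} constructed the scaling limit of the loop erasure. Sapozhnikov and Shiraishi \cite{SS} showed that it is a simple path, from which the Brownian trace is recovered by adding the loops of an independent Brownian soup that it meets. Their conjecture that this property determines the path was proved in the plane by Cai \cite{C} and in space by Cai, Li and Shiraishi \cite{CLS}. We use the decomposition into a path and a soup to move away from $\lambda=1$.

\begin{theorem}\label{main}
There exist $\eps_0,c>0$ and $C<\infty$ such that the following holds if $0<|1-\lambda|\le\eps_0$. The function $G_{\lambda,z_c}$ is finite, and the number $\eta_\lambda(x)$ defined by $G_{\lambda,z_c}(x)=|x|^{-1-\eta_\lambda(x)}$ satisfies
\[
c\le\frac{\eta_\lambda(x)}{1-\lambda}\le C\qquad\text{for all sufficiently large }x\in\Z^3 .
\]
\end{theorem}

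Thus an arbitrarily small charge per loop takes the walk out of the Brownian universality class, and an arbitrarily small reward violates the infrared bound by a power. Infinitely many different critical behaviors occur in this nearest neighbor family. We do not prove that $\eta_\lambda(x)$ converges, and the method does not reach $\lambda=0$.

\begin{conjecture}
For $\lambda$ near $1$, the limit of $\eta_\lambda(x)$ as $x\to\infty$ exists and is differentiable in $\lambda$.
\end{conjecture}

\subsection{Some words about proofs}

The model is a free fermion perturbed by one term for each lattice cycle. If only the cycles smaller than $r$ are perturbed, the interaction is local, and power counting suggests that it is irrelevant beyond scale $r$. The obstacle to the usual expansions is that a cycle of size $r$ is a product of very many fields.

We never expand such a product. Instead, we measure an observable by its worst response to a set of long paths passing nearby. Positivity of the loop measure makes this norm multiplicative and gives the cycles of each scale a bounded total norm. We then argue by compactness, in the manner of Avellaneda and Lin \cite{AL}. The main step is to show that a state which is invisible to smooth fields is invisible to all bounded observables. We surround the observable by a random Cantor dust, dense enough to stop every path and sparse enough to be described by smooth fields at smaller scales.

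This shows that the field is harmonic up to $O(|1-\lambda|)$ at every scale. To find the exponent, we apply the equation of motion at both ends of the two-point function, a device from physics, see, e.g., \cite{RT}. The result is an average of excursion measures of cycles. Its positivity needs a Beurling-type estimate for the interacting cycles. As in \cite{SS}, their thickness ultimately comes from Brownian cut points.

\subsection{Structure of the paper}

Section~\ref{s:def} contains the representations of the model and a hypothesis $\mathsf H(R)$ which is assumed until Section~\ref{s:ind}. The norms are defined in Section~\ref{s:norm}. In Section~\ref{s:lim} we formulate four statements to be proved by induction on the scale. The induction step occupies Sections~\ref{s:silent} and \ref{s:beur}. In Section~\ref{s:ind} we close the induction and verify $\mathsf H(R)$. Theorem~\ref{main} is proved in Section~\ref{s:main}.

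\section{Definitions, notation, and some history}\label{s:def}

We write $\eps=1-\lambda$, assume $|\eps|\le\frac12$, and work on the torus $\T=(\Z/N\Z)^3$. Euclidean balls are denoted by $B(x,r)$, and $B(r)=B(0,r)$.

\subsection{Cycles and loops}

A \emph{cycle} $\sigma$ is an oriented, unrooted, self-avoiding closed path. Each edge gives one cycle of length two. For $U\subset\T$, let $Z(U)$ be the sum of $\prod(-\lambda z^{|\sigma|})$ over all families of disjoint cycles in $U$. We always take $z>0$ smaller than the first positive zero of $Z(\T)$.

We use the following facts on hard-core gases \cite{V,SSo}. As a series in the weights $\lambda z^{|\sigma|}$, the function $-\log Z$ has nonnegative coefficients. They are supported on multisets of cycles with a connected intersection graph, and the series converges for $z$ as above. We call such a multiset $\ell$ a \emph{loop}, and denote its term by $\mu(\ell)$. A loop also stands for the union of its cycles. Let $\mu(A)$ be the mass of the loops meeting $A$, and $\mu(A,A')$ the mass of those meeting both $A$ and $A'$. Then $Z(\T\setminus A)/Z(\T)=e^{\mu(A)}$.

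Let $G_A(x,y)$ be the weight of the walks from $x$ to $y$ that avoid $A$, and $G=G_\emptyset$. By Viennot's theorem \cite{V,H},
\begin{equation}\label{eq:G}
G_A(x,y)=\sum_\gamma z^{|\gamma|}e^{\mu(A\cup\gamma)-\mu(A)},
\end{equation}
where $\gamma$ runs over the simple paths from $x$ to $y$ avoiding $A$. We write $G^{\ge r}$ for the part of $G$ with $\diam\gamma\ge r$, and $G(f,f')=\sum f(x)G(x,y)f'(y)$. All of this remains true if some cycles are given weight zero.

Put $\nu(\sigma)=z^{|\sigma|}e^{\mu(\sigma)}$, and let $\#_\sigma(\ell)$ be the multiplicity of $\sigma$ in $\ell$. Differentiating $\log Z(\T\setminus A)$ gives
\begin{equation}\label{eq:palm}
\sum_{\ell\cap A=\emptyset}\#_\sigma(\ell)\mu(\ell)=\lambda\nu(\sigma)e^{-\mu(\sigma,A)},\qquad \sigma\cap A=\emptyset .
\end{equation}
In words, a loop containing $\sigma$ has the range of $\sigma$ decorated by an independent soup. If $y$ is the mass of the loops containing a cycle from a family $\mathcal C$, then
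\begin{equation}\label{eq:mult}
\lambda\sum_{\sigma\in\mathcal C}\nu(\sigma)\le ye^{2y}.
\end{equation}
Indeed, multiply the weights of $\mathcal C$ by $t$. Then $Z_t/Z_0=\sum_k(-t)^kb_k$, where $b_1\le y$ and $0\le b_k\le b_1^k/k!$ by subadditivity of $A\mapsto\mu(A)$. The left side of \eqref{eq:mult} is $-Z_1'/Z_1$, and $Z_1/Z_0=e^{-y}$.

\subsection{Fermions}

Let $\psi_x,\bpsi_x$ be Grassmann variables, $\tau_x=\psi_x\bpsi_x$, and $\tau^A=\prod_{x\in A}\tau_x$. The integral $\int$ extracts the coefficient of $\tau^\T$. For $r\le\infty$, put
\[
S_r=\sum_x\tau_x-z\sum_x\sum_{y\sim x}\psi_x\bpsi_y+\eps\sum_{\diam\sigma<r}z^{|\sigma|}\tau^\sigma .
\]
The \emph{vacuum} is the functional $\av O=\int Oe^{S_\infty}/\int e^{S_\infty}$. In its expansion each cycle has weight $(\eps-1)z^{|\sigma|}$. Hence, if $\psi^X$ is the product of a set $X$ of odd generators,
\begin{equation}\label{eq:paths}
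\av{\tau^A\psi^X}=\sum_\gamma\pm z^{|\gamma|}e^{\mu(A\cup\gamma)}.
\end{equation}
Here $\gamma$ is a system of disjoint simple paths that avoid $A$ and pair the $\psi$'s of $X$ with its $\bpsi$'s, and the sign is that of the pairing. We write $\ttau^A=e^{-\mu(A)}\tau^A$. Then $\av{\ttau^A\psi_x\bpsi_y}=G_A(x,y)$, and $|\av{\ttau^A\psi^X}|$ is at most the permanent of $G_A$. For disjoint sets, $\av{\ttau^A\ttau^{A'}}=e^{-\mu(A,A')}$. Signs due to reordering odd elements will be suppressed.

\subsection{Regular scales}

A \emph{scale} is a power of two. Fix a smooth radial function $f$, positive in the open unit ball and zero outside. Let $f_r$ be the probability weight proportional to $f(\cdot/r)$, and put
\[
g_r=G(f_r,f_r),\qquad d_r=\tfrac12-g_{2r}/g_r .
\]
For the continuum kernel $e^{-m|x|}/|x|$ one has $d_r=\varpi(mr)$, where $\varpi(t)\sim ct$ at zero and $\varpi$ is bounded below away from zero. Fix $\theta\le\frac1{100}$ so small that $0<\varpi(t)\le2\theta$ implies $t\le1$ and $1.9\le\varpi(2t)/\varpi(t)\le2.1$. Fix $r_0$ so that for $r\ge r_0$ the lattice Green function of mass $m$ has $|d_r-\varpi(mr)|\le\theta/100$. Fix $z_0<\frac16$ whose mass satisfies $\varpi(mr_0)\le\theta/100$.

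Hypothesis $\mathsf H(R)$ says that $z\ge z_0$, $r_0\le R\le|\eps|N$, and
\begin{gather}
|d_r|\le\theta\quad(r_0\le r\le R),\qquad d_R\ge\theta/10,\label{eq:Ha}\\
\mu\{\ell:\ell\cap B(r)\ne\emptyset,\ \diam\ell\ge r\}\le Y,\qquad\max_{|x|\ge r}G(0,x)\le Yg_r\qquad(1\le r\le R).\label{eq:Hb}
\end{gather}
Here $Y$ is a large absolute constant, chosen in Section~\ref{s:ind}. Constants $c,C$ may depend on $Y$ unless called absolute. We put $h_r^2=Yg_r$. Note that $h_{32r}\le h_r/4$ if $r_0\le r\le R/32$.

\section{Norms and states}\label{s:norm}

An \emph{operator} is a linear combination of monomials $\tau^A\psi^X$, in which the $\tau_x$ are treated as independent commuting symbols with $\tau_x^2=0$. The derivative $\partial_X$ acts only on the odd symbols. A functional on the Grassmann algebra is applied to an operator by substituting $\tau_x=\psi_x\bpsi_x$.

For $\Gamma\subset\T$, define $[\tau^A\psi^X]_r(\Gamma)$ by the sum \eqref{eq:paths} with three changes: all paths have diameter less than $r$, the measure $\mu$ is replaced by its restriction $\mu_{<r}$ to loops of diameter less than $r$, and $A\cup\gamma$ must avoid $\Gamma$. Extend by linearity, and set
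\[
\|O\|_{r,H}=\sum_Xw_{r,H}(X)\sup_\Gamma\big|[\partial_XO]_r(\Gamma)\big|,\qquad
w_{r,H}(X)=\sum_\pi\sqrt{j!}\,H^j\prod_{(x,y)\in\pi}G^{\ge r}(x,y).
\]
The supremum is over the sets $\Gamma$ that contain the sites of $X$ and whose components all have diameter at least $r$. The second sum is over the partial pairings $\pi$ of $X$, and $j$ is the number of unpaired elements. Clearly,
\begin{equation}\label{eq:tame}
|\av O|\le\|O\|_{\infty,0},\qquad\|\ttau^A\psi^X\|_{r,H}\le w_{0,H}(X).
\end{equation}

\begin{lemma}\label{l:prod}
Let $O_1,O_2$ be supported in sets $\Omega_1,\Omega_2$ at distance at least $10\max(r_1,r_2)$, and let $G\le h^2$ on $\Omega_1\times\Omega_2$. Suppose that, for each $i$, every component of $D$ has diameter at least $r_i$ or is at distance at least $3r_i$ from $\Omega_i$. Then for $t\ge\max(r_1,r_2)$,
\[
\|O_1O_2\ttau^D\|_{t,H}\le e^{2y}\prod_i\|O_i\|_{r_i,\,h+\sqrt2H},
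\]
where $y$ is the mass of the loops which, for some $i$, have diameter at least $r_i$ and come within distance $r_i$ of $\Omega_i$. If $O_2$ is absent, $h+\sqrt2H$ can be replaced by $H$.
\end{lemma}

\begin{proof}
Consider a term of $[\partial_X(O_1O_2)\tau^D]_t(\Gamma)$. Call a path local if, for some $i$, it has both ends in $\Omega_i$ and diameter less than $r_i$. Call a loop local if, for some $i$, it comes within $r_i$ of $\Omega_i$ and has diameter less than $r_i$. Let $F$ be the union of the local paths and the sets $A$ coming from $O_1,O_2$. Let $F'$ be the union of $D$ and the other paths. Then
\[
\one_{F\cap F'=\emptyset}\,e^{\mu_{<t}(F\cup F')}=e^{\mu_{<t}(F')}\cdot e^{\mu_{\rm loc}(F)}\cdot\big(\one_{F\cap F'=\emptyset}\,e^{-\mu_{\rm loc}(F,F')}\big)\cdot e^{\mu'(F)},
\]
where $\mu'$ is the restriction of $\mu_{<t}$ to the loops counted in $y$ that avoid $F'$. The third factor is the probability that $F$ avoids $F'$ decorated by a Poisson soup of local loops. The fourth is the integral of the indicator that $F$ avoids $\ell_1\cup\dots\cup\ell_k$ against the signed measure $e^{|\mu'|}\sum_k(-1)^k\mu'^{\otimes k}/k!$, whose total variation is at most $e^{2y}$.

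Fix the nonlocal paths, with set of ends $X'$, and both families of auxiliary loops. Add them and $D$ to $\Gamma$, and call the result $\Gamma'$. The remaining sum is $\pm\prod_i[\partial_{X_i}O_i]_{r_i}(\Gamma')$, where $X_i$ is the part of $X\cup X'$ in $\Omega_i$. The components of $\Gamma'$ that can affect the $i$th factor have diameter at least $r_i$, and they contain the sites of $X_i$.

Now use subadditivity to bound $e^{\mu_{<t}(F')}$, sum over the nonlocal paths, and combine with $w_{t,H}(X)$. A pair inside $\Omega_i$ gets weight $G^{\ge r_i}$, and a pair between $\Omega_1$ and $\Omega_2$ at most $h^2$. The lemma follows from
\[
\sum_k\binom ak\binom bk k!\,h^{2k}\sqrt{(a+b-2k)!}\,H^{a+b-2k}\le\sqrt{a!\,b!}\,(h+\sqrt2H)^{a+b}.\qedhere
\]
\end{proof}

An \emph{operator of scale $r$} at $x$ is one supported in $B(x,10r)$, with the norm $\|\cdot\|_r=\|\cdot\|_{r,h_r}$. The dual norm is denoted by $|\cdot|_{x,r}$. A \emph{state of scale $r$} at $x$ is a functional
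\[
\varphi(O)=\int OQ\,e^{S_r},\qquad Q\text{ supported outside }B(x,5r).
\]
States form a linear space. We omit $x$ when it is the origin.

A state $\varphi$ of scale $r$ is almost a state of any smaller scale $\rho$. Suppose $B(x,5\rho)\subset B(5r)$. Let $V=\sum z^{|\sigma|}\tau^\sigma$, summed over the cycles that meet $B(x,5\rho)$ and have diameter in $[\rho,r)$. Then $\varphi(\cdot\,e^{-\eps V})$ is a state of scale $\rho$ at $x$. Expanding the exponential and using Lemma~\ref{l:prod}, \eqref{eq:mult} and \eqref{eq:Hb}, we get
\begin{equation}\label{eq:restr}
|\varphi|_{x,\rho}\le C|\varphi|_r,\qquad|\varphi-\varphi(\cdot\,e^{-\eps V})|_{x,\rho}\le C(r/\rho)\,|\eps|\,|\varphi|_r .
\end{equation}
The vacuum is treated in the same way, with $r=\infty$ and the bounds $C$ and $C|\eps|$.

\section{Scaling limits of states}\label{s:lim}

\subsection{The induction hypotheses}

A \emph{polynomial} is a finite sum of products of fields integrated against continuous, compactly supported kernels. To evaluate it at scale $r$, we take Riemann sums with mesh $1/r$ and divide each field by $h_r$.

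Put $L_0=2^{22}$ and $L=64L_0$. The following statements involve a finite set $\mathcal P$ of polynomials supported in $B(3L)$, and constants $\delta,C_0,\Lambda,K_0,\kappa$. All of them will be chosen in terms of $Y$. Let $\mathcal C_r$ be the set of cycles in $B(r)$ of diameter at least $r/K_0$. For $A\subset B(r)$, put $\cp_r(A)=(G-G_A)(f'_r,f'_r)/g_r$, where $f_r'$ is $f_r$ shifted by $100re_1$.

\begin{itemize}
\item[(C$_r$)] Every state of scale $Lr$ satisfies $|\varphi|_r\le\sum_{P\in\mathcal P}|\varphi(P)|+\delta|\varphi|_{Lr}$, with $P$ evaluated at scale $r$.
\item[(I$_r$)] Every state of scale $\Lambda r$ satisfies $|\varphi-\varphi(1)\av\cdot|_r\le\frac12|\varphi|_{\Lambda r}$.
\item[(O$_r$)] Let $\varphi$ be a state of scale $\Lambda r$ which is invariant under the symmetries of the cube and vanishes on monomials unless they have one more $\psi$ than $\bpsi$. Let $k$ be the convolution of $f_r$ with a probability weight on $B(r)$, and $\psi(k)=\sum k(x)\psi_x$. Then
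\[
|\varphi|_r\le C_0|\varphi(\psi(k))|/h_r+C_0\Lambda^{-7/2}|\varphi|_{\Lambda r}.
\]
\item[(K$_r$)] $\sum_{\sigma\in\mathcal C_r}\nu(\sigma)\cp_r(\sigma)\ge\kappa$.
\end{itemize}

Let $M=4\Lambda$.

\begin{theorem}\label{t:ind}
There is a scale $r_1$ such that, if $|\eps|$ is small enough and $\mathsf H(R)$ holds, then the four statements hold for all $r_1\le r\le R/M^2$.
\end{theorem}

Statement (O) yields an approximate equation of motion. For $r=r_1M^j$, let $k_r=f_r*f_{r/M}*\dots*f_{r_1}$.

\begin{lemma}\label{l:eom}
Let $\Lambda$ be large in terms of $C_0$, and $|\eps|$ small. Suppose that $r=r_1M^j\le R/M^2$ and that \textup{(O)} holds at all scales in $[r_1,r)$. Then there is $m_r\in\R$ such that $E_r=r^2h_r^{-1}\psi((-\Delta+m_r)k_r)$ satisfies
\begin{equation}\label{eq:eom}
|\varphi(E_r)|\le C|\eps|\,|\varphi|_r\quad\text{for all states of scale }r.
\end{equation}
Moreover, $|m_r|\le Cr^{-2}$ and $|m_r-m_{r/M}|\le C|\eps|r^{-2}$. Here $C$ may depend on $r_1$ and $\Lambda$. The same holds with $\bpsi$ in place of $\psi$.
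\end{lemma}

\begin{proof}
For $r=r_1$, take $m_r=z^{-1}-6$ and use $\varphi(\partial S_r/\partial\bpsi_x)=0$.

Let $e_r$ be the best constant in $|\varphi(E_r)|\le e_r|\varphi|_r$, and let $\varphi$ be a state of scale $\Lambda r$. Averaging over the cubic group and over the phase of the fields does not increase the norm. So \eqref{eq:restr} and (O$_r$) give
\[
|\varphi(E_r)|\le C_0e_r|\varphi(\psi(k_r))|/h_r+\big(C_0e_r\Lambda^{-7/2}+C(\Lambda)|\eps|\big)|\varphi|_{\Lambda r}.
\]
By the Hahn--Banach theorem, there is a real $b$ with $|b|\le C_0e_r$ such that $|\varphi(E_r-b\psi(k_r)/h_r)|$ is bounded by the last term alone. Put $m_{Mr}=m_r-b/r^2$ and average over translations with weight $f_{Mr}$. Since $h_r/h_{Mr}\le M^{0.6}$, we obtain
\[
e_{Mr}\le CC_0\Lambda^{2+0.6-3.5}e_r+C(\Lambda)|\eps|\le\tfrac12e_r+C(\Lambda)|\eps|.
\]

It remains to check at each step that $r^2m_r$ stays bounded. By \eqref{eq:Ha}, $\sum_{|x|\le Kr}G(0,x)\ge cK^{1.9}r^3g_r$. Hence there is $y$ with $100r\le|y|\le Cr$ and $G(k_r,f_r(\cdot-y))\ge cg_r$. Apply \eqref{eq:eom} to $\av{\cdot\,\bpsi(f_r(\cdot-y))e^{-\eps V}}/h_r$. This gives $cr^2|m_r|\le C+C|\eps|(1+r^2|m_r|)$, as required.
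\end{proof}

\subsection{Good sequences}

Consider a sequence of systems satisfying $\mathsf H(R)$, with $\eps\to0$, and a sequence of scales $u\le R$ tending to infinity. From now on lengths are measured in units of $u$ and fields in units of $h_u$. Limits are taken along a fixed free ultrafilter, and ``bounded'' means bounded along the sequence. The sequence is \emph{good} in either of two cases:
\begin{itemize}
\item it is \emph{inductive}: the four statements hold at all lattice scales from $r_1$ up to a fixed positive multiple of $u$;
\item it is \emph{slow}: it is extracted diagonally by letting first $\eps\to0$ with $u$ fixed, and then $u\to\infty$.
\end{itemize}
In the slow case, for fixed $u$, all local algebras are finite dimensional. We may therefore take $\eps$ so small that bounded states can be replaced, uniformly and with negligible error, by functionals satisfying the integration by parts identities of the free lattice action. Multiplying $u$ by a fixed small power of two preserves goodness.

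A \emph{field series} is a sum of homogeneous polynomials with a common compact support, whose kernel of degree $k$ is bounded by $C\delta_k^k/\sqrt{k!}$ for some $\delta_k\to0$. An operator is \emph{tame} if it is a finite sum of products of field series and of convex combinations of $\ttau^D$, with $D$ in a bounded region. By \eqref{eq:tame}, tame operators are bounded in $\|\cdot\|_{\rho,H}$ for all $\rho$ and $H$.

A sequence $\varphi$ of functionals is \emph{admissible} in an open set $\Omega$ if the following hold on each compact $\Omega'\subset\Omega$.
\begin{itemize}
\item $|\varphi(\psi^X)|\le Cw_{0,C}(X)$.
\item Let $\rho$ be small in terms of $\Omega'$, let $T$ be tame, and let $x$ be at distance at least $50\rho$ from its support. Then $\varphi(\cdot\,T)$ is within $o(1)$, in $|\cdot|_{x,\rho}$, of a state of scale $\rho$ at $x$, whose norm is bounded in terms of the norms of $T$.
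\end{itemize}
By Lemma~\ref{l:prod} and the proof of \eqref{eq:restr}, the vacuum is admissible in $\R^3$, and a bounded state of scale $r$ is admissible in $B(4r)$. Multiplication by a tame operator preserves admissibility off its support. Multiplication by a bounded operator of scale $\rho\le r/32$ preserves it off $B(50\rho)$, because $(1+\sqrt2)h_{32\rho}\le h_\rho$. The vacuum may also be multiplied by $\ttau^\sigma$ for a cycle of unbounded size.

\subsection{Limits are free}

From here to the end of Section~\ref{s:beur}, a good sequence is fixed. We write $\LL=-\Delta+m^2$.

\begin{lemma}\label{l:free}
The function $G$ converges weakly to $\G(x,y)=ae^{-m|x-y|}/(4\pi|x-y|)$, where $c\le a\le C$ and $0\le m\le\lim1/R$. For admissible $\varphi$, let
\[
K_{p,q}=\lim\varphi\big({:}\psi(x_1)\cdots\psi(x_p)\bpsi(y_1)\cdots\bpsi(y_q){:}\big),
\]
with Wick ordering with respect to $\G$. These kernels are annihilated by $\LL$ in each variable. On compact sets, they and their derivatives of any fixed order in each variable are bounded by $C\delta_k^k\sqrt{k!}$, where $k=p+q$ and $\delta_k\to0$. For the vacuum, they vanish when $k\ge1$.
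\end{lemma}

\begin{proof}
Suppose that the sequence is inductive. By Lemma~\ref{l:eom} at scale $\rho$, the limit of $G$, convolved with $\lim k_\rho$, is annihilated by $-\Delta+\lim m_\rho$ outside $B(C\rho)$. This limit is nonzero and nonnegative. Hence $\lim m_\rho$ is a number $m^2\ge0$ independent of $\rho$, and $\LL G=0$ off the origin.

The limit is bounded at infinity by \eqref{eq:Hb}, and its mass in $B(\rho)$ is $O(\rho^{1.9})$ by \eqref{eq:Ha}. So it equals $\G+b$, with $a,b\ge0$ and $mb=0$. The ratios in \eqref{eq:Ha} force $a>0$. If $R\to\infty$, they force $m=b=0$. If $R$ is bounded, then $d_R\ge\theta/10$ forces $m>0$, and $d_R\le\theta$ gives $mR\le1$.

In the same way, the limiting moments of $\varphi$ solve the equation off the diagonals. They are dominated by sums of products of $\G$. The only possible singularities are therefore multiples of $\G(x_i,y_j)$. To identify the coefficients, let $P$ be a polynomial supported away from $x$, and iterate (I) for $\varphi(\cdot\,P)-\varphi(P)\av\cdot$ at $x$. Its norm at scale $\rho$ tends to zero with $\rho$. Applied to $\psi(f_\rho)\bpsi(f_\rho)/g_\rho$, centered at $x$, this shows that the coefficient is $\lim\varphi(P)$. Thus Wick ordering removes all singularities.

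In the slow case, the free lattice identities say directly that the lattice Wick kernels solve the lattice equation. The constant $b$ is excluded as above, and we pass to the limit.

The mean value property and the moment bound give $|K_{p,q}|\le C^{k+1}\sqrt{k!}$. Restriction from $L^2$ solutions to a Sobolev space on a smaller domain is a compact operator. Its norm on the $p$th exterior power is the product of its first $p$ singular values. This gives the factor $\delta_k^k$. Finally, the kernels of the vacuum are bounded on the whole space, so they are constant. They vanish by antisymmetry and the identification of $G$.
\end{proof}

We call $\varphi$ \emph{silent} in $\Omega$ if all its kernels, including $K_{0,0}=\lim\varphi(1)$, vanish there. A state of scale $r$ is silent if it is silent in $B(4r)$.

\begin{lemma}\label{l:runge}
\textup{(a)} Let $\varphi$ be admissible in $\Omega$, and let $\chi\in C_c^\infty(\Omega)$ equal one in an open set $\Omega'$. There is a field series $P_\varphi$, supported on the support of $\nabla\chi$, such that $\varphi-\av{\cdot\,P_\varphi}$ is silent in $\Omega'$.

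\textup{(b)} If $\varphi$ is a bounded state of scale $r$, this difference is within $o(1)$ of a silent state of scale $r/64$ and norm at most $C|\varphi|_r$. For each bounded operator $O$ of scale $r/64$, there is a field series $P^O$, supported in $B(3r)$ and independent of $\varphi$, such that $\av{OP_\varphi}=\varphi(P^O)+o(1)$. After rescaling, the series $P^O$ with $\|O\|\le1$ lie in a family that depends only on $Y$ and is precompact in all the norms above.
\end{lemma}

\begin{proof}
Apply $K\mapsto a^{-1}\LL(\chi K)=-a^{-1}[\Delta,\chi]K$ in each variable of $K_{p,q}$. Use the result, divided by $p!q!$, as the kernel of a Wick monomial in the conjugate fields. Let $P_\varphi$ be the sum of these monomials. Since $\G*a^{-1}\LL(\chi K)=\chi K$, Wick's rule gives (a).

For (b), take $\chi$ equal to one on $B(2r)$ and supported in $B(3r)$. The first assertion follows from Lemma~\ref{l:prod} and \eqref{eq:restr}. The number $\av{OP_\varphi}$ pairs the kernels of $\varphi$ with those of $\av{O\,\cdot}$. Moving $[\Delta,\chi]$ onto the latter defines $P^O$. Lemma~\ref{l:free} gives the bounds.
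\end{proof}

\section{Silent states vanish}\label{s:silent}

\begin{theorem}\label{t:silent}
If $\delta$ is small in terms of $Y$, then every bounded silent state $\varphi$ of scale $L_0\le R$ satisfies $|\varphi|_1\to0$.
\end{theorem}

\subsection{A random dust}

Let $s_0=2^{13}L$ and $p_0=(4s_0)^{-3}$. Fix a power of two $B_0\ge2^{11}L$ such that $(1-p_0/2)^{p_0B_0/8}\le\frac12$. A \emph{block} is a ball $B(x,s)$. Its dust of depth $0$ is the ball itself. To define the dust of depth $j+1$, put $s'=s/B_0$ and choose uniformly one of the $1/p_0$ cosets of $s_0s'\Z^3$ in $x+\frac14s'\Z^3$. For each point $y$ of this coset in $B(x,s/2)$, take an independent dust of depth $j$ in $B(y,s')$.

\begin{claim}\label{c:hit}
A connected set that meets $B(x,s/4)$ and leaves $B(x,s)$ meets the dust with probability at least $p_0/2$, at every depth.
\end{claim}

\begin{proof}
The set crosses, in the same sense, at least $B_0/8$ of the possible smaller blocks. With probability at least $p_0$, the chosen coset contains at least $p_0B_0/8$ of them. Use induction and the choice of $B_0$.
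\end{proof}

Fix $\alpha>0$. In each of the shells $\{2^{12}<|x|<2^{13}\}$ and $\{2^{13}<|x|<2^{14}\}$, take many separated concentric layers. Fill each layer with very small blocks, centered on an independent random coset as above, and put a dust of depth $j$ in each block. Let $D$ be the union. By Claim~\ref{c:hit}, with enough layers,
\begin{equation}\label{eq:kill}
\text{a connected set crossing either shell avoids $D$ with probability at most $\alpha$.}
\end{equation}
The layers and the size of the blocks do not depend on $j$.

\begin{claim}\label{c:smooth}
If $\Psi$ is admissible and silent near the two shells, then $\lim\Psi(\ttau^D)\to0$ as $j\to\infty$, uniformly in the realization of $D$.
\end{claim}

\begin{proof}
Suppose that the sequence is inductive. Let $q_j$ be the supremum of $|\lim\varphi(\ttau^{D'})|$ over dusts $D'$ of depth $j$ in small blocks $B(s)$ and silent states $\varphi$ of scale $Ls$ and norm at most one. Then $q_0\le C$. By Lemma~\ref{l:runge}, any bounded state $\varphi'$ of scale $64Ls$ satisfies
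\begin{equation}\label{eq:replace}
\lim|\varphi'(\ttau^{D'}-P^{\ttau^{D'}})|\le Cq_j\lim|\varphi'|_{64Ls}.
\end{equation}

Now let $D'$ have depth $j+1$ in $B(s)$, with parts $D_1,\dots,D_b$, and let $\varphi$ be as in the definition of $q_{j+1}$. By (C$_s$), $\lim|\varphi|_s\le\delta$. The operator $\ttau^{D'}$ is a bounded multiple of $\prod\ttau^{D_i}$. Replace the factors by their field series one at a time, using \eqref{eq:replace}. This is allowed because the other factors are tame and, by the choice of $s_0$, far enough away. The last term vanishes, since $\varphi$ is silent. Hence $q_{j+1}\le C\delta q_j$, where $C$ depends only on $Y$ and the absolute constant $B_0$. We fix $\delta=1/(2C)$, so that $q_j\to0$. The same replacement in the finitely many blocks of $D$ proves the claim.

In the slow case, perform the construction of Lemma~\ref{l:runge}(a) on the lattice. It reproduces all lattice Wick kernels near the shells, and hence the whole functional there. Thus $\Psi(\ttau^D)=\av{\ttau^DP_\Psi}+o(1)$. The kernels of $P_\Psi$ tend to zero and obey the bounds of Lemma~\ref{l:free}, so the limit is zero.
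\end{proof}

\begin{claim}\label{c:screen}
Let $O'$ be supported in $B(200)$. There are numbers $c_D$ with $|c_D|\le C\|O'\|_{2^{10}}$ such that
\[
\big\|\E[(O'-c_D)\ttau^D]\big\|_{2^{16}}\le C\alpha\|O'\|_{2^{10}} .
\]
\end{claim}

\begin{proof}
Let $t=2^{16}$ and $c_D=[O'\ttau^D]_t(\emptyset)/[\ttau^D]_t(\emptyset)$. Expand $[\partial_XO'\,\ttau^D]_t(\Gamma)$ as in the proof of Lemma~\ref{l:prod}, with $r_1=2^{10}$. Each term is bounded as there, and it vanishes unless $\Gamma$ and all nonlocal paths avoid $D$.

If $\Gamma$ meets $B(2^{13})$, then it crosses the outer shell, since its components have diameter at least $t$. This is always the case for $X\neq\emptyset$. By \eqref{eq:kill}, averaging over $D$ gains a factor $\alpha$.

Otherwise $X=\emptyset$. The terms whose paths stay in $B(2^{13})$ depend on $\Gamma$ only through $\one_{\Gamma\cap D=\emptyset}$, so they cancel the corresponding terms of $c_D[\ttau^D]_t(\Gamma)$. In every other term a path crosses the inner shell, and we again gain a factor $\alpha$.
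\end{proof}

\subsection{Proof of Theorem~\ref{t:silent}}

Let $O$ be a bounded operator of scale $1$. The functional $\varphi(O\,\cdot)$ is admissible in $\{50<|x|<4L_0\}$. We first remove the low spherical modes from its kernels, by inserting fields in the collars $\{100<|x|<200\}$ and $\{2^{22}<|x|<2^{23}\}$.

Multiplication by $\psi(v)$ acts on the kernels as the sum of two operations: integration of a variable against $v$, and exterior multiplication by $\G*v$ in a conjugate variable. Let $e$ be a \emph{mode}, that is, a spherical harmonic times the regular or the decaying radial solution of $\LL e=0$.

If $v=a^{-1}\LL(\chi e)$, with $\chi=1$ between the collars, only the second operation survives. Between the collars it is exterior multiplication by $e$.

If $e$ is decaying, take instead $v$ in the inner collar, with the same spherical harmonic, orthogonal to the regular mode and with $\int ve=1$. Then $\G*v=0$ between the collars. Only the first operation survives, and it extracts the coefficient of $e$. For regular $e$, use the outer collar.

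The composition of these two operations deletes the components containing $e$ and preserves all others. Do this for both kinds of fields and all modes of degree at most $l$, each time in slightly narrower collars. We obtain a finite sum $P=\sum P_{\rm in}P_{\rm out}$, with $P_{\rm in}$ and $P_{\rm out}$ supported in the two collars. Near the shells, the kernels of $\Psi=\varphi(OP\,\cdot)$ are those of $\varphi(O\,\cdot)$, projected in every variable onto degrees greater than $l$. In particular, $\lim\Psi(1)=\lim\varphi(O)$.

Let $W=\E[\ttau^D]$. By the bounds of Lemma~\ref{l:free} and dominated convergence,
\[
\lim\av{WP_\Psi}\longrightarrow\lim\varphi(O)\qquad\text{as }l\to\infty,
\]
uniformly in the law of $D$. Fix $l$. By Lemma~\ref{l:runge}(a) and Claim~\ref{c:smooth}, the left side differs from $\lim\Psi(W)$ by an amount that vanishes as $j\to\infty$. On the other hand, Claim~\ref{c:screen} with $O'=OP_{\rm in}$ and Lemma~\ref{l:prod} give
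\[
\Psi(W)=\sum\E\big[c_D\,\varphi(\ttau^DP_{\rm out})\big]+O_l(\alpha).
\]
The functionals $\varphi(\cdot\,P_{\rm out})$ are silent near the shells, so the sum also vanishes as $j\to\infty$. Letting $j\to\infty$, $\alpha\to0$ and $l\to\infty$, in this order, we get $\lim\varphi(O)=0$.\qed

\subsection{Consequences}

Theorem~\ref{t:silent} and Lemma~\ref{l:runge}(b) show that
\begin{equation}\label{eq:ope}
\varphi(O)=\varphi(P^O)+o(1)
\end{equation}
for bounded operators of scale $\rho$ and bounded states of scale $L\rho\le R$. We write $O\equiv P^O$. This replacement can be made in a vacuum expectation whose other factors are tame and lie outside $B(50L\rho)$. Taking $O=\psi_x$ and using translation invariance, we see that the moments of admissible functionals converge locally uniformly off the diagonals.

\begin{proposition}\label{p:CIO}
One can choose $\mathcal P$, $C_0$ and an arbitrarily large $\Lambda$ in terms of $Y$, so that \textup{(C)}, \textup{(I)} and \textup{(O)} hold at the unit scale along every good sequence with $R\ge M^2$.
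\end{proposition}

\begin{proof}
For (C), take for $\mathcal P$ a sufficiently fine finite net of the precompact family of the series $P^O$.

Let $\varphi$ be a state of scale $\Lambda$ and norm one. By scaling, its kernels of degree $k$ are bounded in $B(\Lambda)$ by $(C\Lambda^{-1/2})^k\sqrt{k!}$, and each derivative gains a factor $C/\Lambda$. The constant term of $P^O$, in Wick order, is $\lim\av O$. Thus \eqref{eq:ope} gives (I), with $C\Lambda^{-1/2}$ in place of $\frac12$.

In (O), only the kernels $K_{q+1,q}$ occur, and we need them in $B(3L)$. By cubic symmetry, $K_{1,0}$ has no spherical modes of degrees one and two. It is therefore $K_{1,0}(0)$ times the radial solution, up to $O(\Lambda^{-7/2})$. The kernel $K_{2,1}$ is even and vanishes at the origin by antisymmetry, so it is $O(\Lambda^{-3/2-2})$. The kernel $K_{3,2}$ vanishes at the origin, so it is $O(\Lambda^{-5/2-1})$. The remaining kernels have $k\ge7$. Hence $|\lim\varphi(O)|\le C|K_{1,0}(0)|+C\Lambda^{-7/2}$, while $|K_{1,0}(0)|\le|\lim\varphi(\psi(k))|+C\Lambda^{-7/2}$. The constants do not depend on $\Lambda$.
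\end{proof}

\section{Beurling-type estimate for cycles}\label{s:beur}

\subsection{Preliminaries}

\begin{lemma}\label{l:base}
If $K_0\ge100$ and $\kappa$ is less than an absolute constant, then \textup{(K)} holds at every fixed scale $\rho\le1$ of a slow sequence.
\end{lemma}

\begin{proof}
It suffices to consider $\lambda=1$. By differentiating \eqref{eq:G}, we see that $\nu(\sigma)(G-G_\sigma)(x,y)$ is the weight of the walks from $x$ to $y$, each counted as many times as it erases $\sigma$. So we need a walk started at distance $100r$ to erase a cycle of $\mathcal C_r$ within time $Cr^2$, with probability bounded below.

We use \cite[Theorem 3.1]{SS}. With probability at least $1-C\alpha$, the loop erasure of a walk run to distance $n$ has the following property: a walk started within $\alpha^2n$ of it hits it before moving by $\sqrt\alpha\,n$, with probability at least $1-\alpha^c$.

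Let the walk follow the straight segment to the origin within uniform distance $r/100$, with the above property for a small fixed $\alpha$. Let it then leave the segment, make a detour inside $B(r)$, and return close to the loop erasure at distance $r/4$ from the origin. All this has probability bounded below. The ensuing hit erases a cycle of $\mathcal C_r$.
\end{proof}

Thus (K) holds at all small scales of any good sequence.

\begin{lemma}\label{l:zero}
Let $A\subset B(\rho)$, and let $A'$ be a bounded set outside $B(50L\rho)$. Then $\lim\mu(A,A')\le\omega(\lim\cp_\rho A)$, where $\omega(0+)=0$ and $\omega$ depends only on $Y$.
\end{lemma}

\begin{proof}
Add the terms $-t_i\psi(v_i)\bpsi(v_i')$ to the action, where $0\le v_i,v_i'\le v$ and $v$ is supported away from $B(\rho)$. This adds directed edges to the cycle gas, with factor $1$ in place of $\lambda$ for the cycles that use them. The coefficient of $t_1\cdots t_p$ in $-\log Z$ is a sum of nonnegative loop weights. Removing $A$ deletes the loops that meet $A$. The resulting decrease is therefore largest when all the test functions equal $v$. In that case $(\psi(v)\bpsi(v))^2=0$, and the decrease is
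\[
(p-1)!\,\big(G(v,v)^p-G_A(v,v)^p\big).
\]
The limit of $G-G_A$ is a nonnegative solution in each variable outside $B(\rho)$. By the Harnack inequality, the display tends to zero with $\cp_\rho A$. These coefficients are the cumulants of the bilinear terms, so every nonconstant kernel of $\av{\ttau^A\,\cdot}$ tends to zero. Hence $P^{\ttau^A}\to1$. Finally, $e^{-\mu(A,A')}=\av{\ttau^A\ttau^{A'}}$.
\end{proof}

A \emph{grain} of size $s$ is a translate of $U_s=\exp(\lambda\sum_{\sigma\in\mathcal C_s}z^{|\sigma|}\tau^\sigma)$, normalized to have mean one. It is a convex combination of operators $\ttau^D$. Inserting it gives the cycles of $\mathcal C_s$ weight zero, so it affects only loops of diameter at least $s/K_0$. Many small grains act as a killing potential, as in the crushed ice problem \cite{RaT}.

\begin{lemma}\label{l:ice}
Let $\Omega$ be a spherical shell or a finite union of cubes, and let $v>0$. There are normalized products $U$ of grains of size $s$ in $\Omega$ such that, as $s\to0$, the moments of $\lim\av{U\,\cdot}$ outside $\overline\Omega$ converge to the Gaussian ones with covariance $a(\LL+v\one_\Omega)^{-1}$. The convergence is uniform over good sequences.
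\end{lemma}

\begin{proof}
By scaling, the Wick kernel of $P^{U_s}$ of order $(p,p)$ has total variation at most $(Cs)^p/p!$. Its term of order $(1,1)$ changes the covariance far away by $-b_ss\,\G(x,0)\G(0,y)(1+o(1))$. In the convex combination $U_s$, a single cycle $\sigma$ has weight at least $c\nu(\sigma)$, by \eqref{eq:mult}. Thus (K$_s$) and the Harnack inequality give $c\kappa\le b_s\le C$.

Put the grains on a cubic grid of density $v/(ab_ss)$, replace them by their series, and apply Wick's rule. A term with $n$ pairs of fields on the grains is a determinant. Its entries vanish within a grain and are at most $C/|x_i-x_j|$ between grains. Put $k_{ij}=1+|x_i-x_j|^{-1}$, or $k_{ij}=1$ if $x_i=x_j$. By Hadamard's inequality, up to a power of $n$ from the external fields, these terms contribute at most
\[
\frac{C^n}{n!}\E\prod_i\Big(\sum_jk_{ij}^2\Big)^{1/2}\le\frac{C^n}{n!}\Big(\E\prod_i\sum_jk_{ij}^{5/4}\Big)^{4/5}\le\frac{(Cn^{4/5})^n}{n!},
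\]
where $x_1,\dots,x_n$ are independent uniform grain centers. For the last step, expand the product into $n^n$ terms. Each is at most $C^n$, because $|x|^{-5/4}$ is locally square integrable.

We can therefore pass to the limit term by term. Nearby or coinciding centers are negligible by the same integrability. The limit is the Fredholm expansion for the potential $v\one_\Omega$, whose denominator is a positive regularized determinant.
\end{proof}

\subsection{Cycles are hittable}

For a closed set $F$, let $\G_F$ be $a$ times the Dirichlet Green function of $\LL$ in $\R^3\setminus F$, extended by zero.

\begin{proposition}\label{p:beur}
Fix $\rho_0,\alpha>0$. One can discard a family of cycles of total $\nu$-weight at most $\alpha$ so that the following holds. For any sequence $\sigma$ of remaining cycles of diameter at least $\rho_0$, with local Hausdorff limit $F$, we have $G_\sigma\to\G_F$ weakly, and every point of $F$ is regular.
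\end{proposition}

\begin{proof}
\emph{One barrier.} Let $B_1=2^{11}L^2$ and $\vartheta>0$. There are a product $U$ of grains in $\{2^{10}L<|x|<2^{11}L\}$ and a uniformly bounded linear functional $c(\cdot)$ with this property: for each bounded $O$ of scale $1$, the operator $(O-c(O))U$ is equivalent to a field series of norm at most $\vartheta\|O\|_1$ at scale $B_1$.

Indeed, replace $O$ by $P^O$, and let $c(O)$ be its Gaussian expectation with Dirichlet condition on the shell. Apply Lemma~\ref{l:ice} with $v$ large and then $s$ small. The fields on the two sides of the shell decouple. Hence all the exterior kernels of $\av{(P^O-c(O))U\,\cdot}$ tend to zero, uniformly in $O$ by precompactness. Now use \eqref{eq:ope}.

\emph{Many barriers.} Let $b$ be a ball of radius $\rho=c\rho_0B_1^{-J}$. Surround it by barriers $U_j$ at the scales $\rho_j=\rho B_1^j$, $0\le j<J$, and then by a separating wall $\Sigma$ of radius $\rho_0/4$. Let $W_j$ be the normalized product of the first $j$ barriers. We claim that, for suitable numbers $c_j$, the operator $T_j=(\ttau^b-c_j)W_j$ is equivalent to one of norm at most $(C\vartheta)^j$ at scale $\rho_j$.

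By \eqref{eq:Hb}, $c(W_j)=\lim\av{W_jU_j}+O(\vartheta)$ is bounded below. The induction step is the barrier property applied to $T_j-c(T_j)W_j/c(W_j)$.

Let $\mu'$ and $\nu'$ refer to the model with all the grains inserted. Comparing $\av{T_J}$ with $\av{T_J\ttau^\Sigma}$ gives $\lim\mu'(b,\Sigma)\le(C\vartheta)^J$. Let $y_j(\sigma)$ be the $\mu$-mass of the loops that meet $\sigma$ and contain a cycle deleted by $U_j$. For $\diam\sigma\ge\rho_0$ we have $\nu'(\sigma)\ge\nu(\sigma)\exp(-\sum_jy_j(\sigma))$. By \eqref{eq:mult},
\[
\lim\nu\Big\{\sigma:\diam\sigma\ge\rho_0,\ \sigma\cap b\ne\emptyset,\ \sum_jy_j(\sigma)\le2tJ\Big\}\le(C\vartheta e^{2t})^J .
\]
Choose $t$ so that the loops of diameter at least $\rho_j$ meeting the $j$th shell have mass at most $t-1$. This choice does not depend on $\vartheta$. Then choose $\vartheta$ so small that the bound is at most $C2^{-J}$ after summing over balls $b$ centered on a $\frac\rho4$-net of $B(J)$. We discard these cycles for all $J\ge J_0(\alpha)$, up to an index tending slowly to infinity along the sequence.

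\emph{Thick pieces.} Let $\sigma$ be a remaining cycle that meets $b$. Since $y_j\le C(\vartheta)$, we have $y_j(\sigma)\ge t$ for a fixed fraction of the indices $j$. For such $j$, the loops that meet both $\sigma$ and the $j$th shell, and have diameter in $[c(\vartheta)\rho_j,\rho_j]$, have mass at least one. Cover their region by boundedly many much smaller balls. By Lemma~\ref{l:zero}, the part $A_j$ of $\sigma$ in one of them has capacity bounded below, uniformly in $j$.

\emph{Wiener's test.} Let $v$ be a smooth probability weight on $b$. Let $A$ and $y$ be at distance at least $\rho'\gg\rho_j$ from $b$. Apply \eqref{eq:ope} to $\psi(v)\ttau^{A_j}$ and to $\ttau^{A_j}$, and bound the kernels of $\av{\cdot\,\ttau^A\bpsi_y}$ by permanents. Only the constant part of the linear kernel contributes to leading order, and
\[
\lim G_{A_j\cup A}(v,y)=p_j\lim G_A(v,y)+O(\rho_j/\rho')\,\G(v,y).
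\]
Here $p_j$ is the ratio of the fluxes of $\lim G_{A_j}(v,\cdot)$ and $\G(v,\cdot)$ through a large sphere. By the Harnack inequality, $p_j\le1-c$.

As $J\to\infty$, we can use arbitrarily many pieces at widely separated small scales. Therefore $\lim G_\sigma(v,y)\to0$ as $b$ shrinks to a point of $F$, locally uniformly in that point. Off $F$, the limit of $G_\sigma$ is a nonnegative fundamental solution dominated by $\G$, by Lemma~\ref{l:free}. The maximum principle, applied to its mollifications, finishes the proof.
\end{proof}

\subsection{Cycles are present}

\begin{proposition}\label{p:soup}
If $A$ is a finite union of cubes, then $\av{\ttau^A\,\cdot}$ converges to the Gaussian functional with covariance $\G_A$. The ranges of macroscopic loops converge locally, under $\mu$, to the Brownian loop measure with mass $m$.
\end{proposition}

\begin{proof}
Walks avoiding $A$ are not affected by grains inside $A$. Thus Lemma~\ref{l:ice}, with $v\to\infty$, gives $\lim G_A\le\G_A$. Equality follows from Lemma~\ref{l:free}. The higher Wick kernels with respect to $\G_A$ are solutions that vanish at the boundary and at infinity, by the permanent bound. So they are zero.

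Let $b$ be a cube of small side $s$, at distance at least $100Ls$ from $A$. By \eqref{eq:ope}, $\lim e^{-\mu(b,A)}$ is given by a series involving only the Dirichlet Green functions. The same series is obtained for the killed simple random walk. Its loop measure converges to the Brownian one, as follows from \cite[Theorem 2.2]{SS}.

By inclusion--exclusion, this identifies the limit law of the loops meeting $b$, outside the $100Ls$-neighborhood of $b$. It also gives tightness of their diameters. Sum over the cubes of a grid, weight each loop by the inverse of the number of cubes that it meets outside that neighborhood, and let $s\to0$.
\end{proof}

\begin{proposition}\label{p:K}
One can choose $K_0$ and then $\kappa$ in terms of $Y$, so that \textup{(K)} holds at the unit scale along every good sequence with $R\ge M^2$.
\end{proposition}

\begin{proof}
The constants below do not depend on $\kappa$. We rescale so that the family $\mathcal C$ in (K) consists of the cycles in $B(K_0)$ of diameter at least one.

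\emph{Large cycles exist.} Let $A$ be a ring of cubes of thickness two around the boundary of a square of side $20$. Remove $A$, and consider also the twisted model in which the edges crossing the square have weight $-z$. This multiplies the weight of each walk and loop by a sign. The proof of Lemma~\ref{l:prod} tolerates signs on nonlocal paths and loops. So the twisted functional is admissible in a ball $B'$ far from the square.

The two-point functions of the two models differ by twice the weight of the odd walks. In $B'$ the limit of this difference is a nonnegative solution in each variable. It is bounded below at a pair of points joined by a tube through the ring, by Proposition~\ref{p:soup}. By the Harnack inequality, it is also bounded below on the diagonal.

For a cube $b$ of side $s$ at the center of $B'$, \eqref{eq:ope} now shows that the two expectations of $\ttau^b$ differ by at least $cs-Cs^2$. The logarithm of their ratio is twice the mass of the odd loops that meet $b$ and avoid $A$. An odd loop contains an odd cycle, which meets the square and has diameter at least one. Fix $s$ small. By Proposition~\ref{p:soup}, we can then choose $K_0\ge100$ so that the loops containing a cycle of $\mathcal C$ have mass at least some $c_1>0$.

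\emph{Dense subcontinua of Brownian loops are not polar.} The cut points of a three dimensional Brownian path almost surely have Hausdorff dimension greater than one \cite{L}. So the cut points of the first half of a Brownian loop carry a measure of finite energy. The second half has zero mass for this measure, since points are polar.

Take a short arc of positive mass that is disjoint from the second half. On it, take three consecutive compact sets $F_1,F_2,F_3$ of cut points, each of positive mass. Removing any point of $F_1$ and any point of $F_3$ separates $F_2$ from the second half. Hence a subcontinuum sufficiently close to the whole loop contains $F_1$ or $F_3$.

Consider the loops of diameter at least $\frac12$ that meet $B(2K_0)$. It follows that there are $\alpha>0$ and a compact set $\mathcal K$ of ranges, omitting Brownian mass at most $c_1/4$, with this property: every subcontinuum within Hausdorff distance $\alpha$ of a range in $\mathcal K$ has Newtonian capacity at least $\alpha$.

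\emph{Conclusion.} Suppose that (K) fails. The cycles of $\mathcal C$ with $\cp(\sigma)>\sqrt\kappa$ then have weight at most $\sqrt\kappa$. Cut each of the others into small pieces and apply Lemma~\ref{l:zero}. By \eqref{eq:palm} and \eqref{eq:mult}, the loops that contain such a cycle and leave its $\alpha$-neighborhood have total mass tending to zero with $\kappa$. Discard also the exceptional cycles of Proposition~\ref{p:beur}, of weight at most $c_1/8$.

If $\kappa$ is small, there remains a sequence of cycles with $\cp(\sigma)\le\sqrt\kappa$ and $G_\sigma\to\G_F$, where $F$ is a subcontinuum within distance $\alpha$ of a range in $\mathcal K$. Then $\lim\cp(\sigma)\ge c(K_0)\alpha$, which is a contradiction for small $\kappa$.
\end{proof}

\section{Induction on scales}\label{s:ind}

\subsection{Proof of Theorem~\ref{t:ind}}

By Propositions~\ref{p:CIO} and \ref{p:K}, none of the four statements can fail along a slow sequence. Hence there is $r_1$ such that, for each fixed $r\ge r_1$, they hold when $|\eps|$ is small enough.

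If the theorem were false, there would be a sequence with $\eps\to0$ and a first failing scale $u$. By the choice of $r_1$, we have $u\to\infty$. The sequence is therefore inductive, which contradicts the same two propositions.\qed

\subsection{Reaching the critical point}

We return to lattice units.

\begin{proposition}\label{p:boot}
If $Y$ is a large absolute constant and $\eps\ne0$ is small, then for every large $N$ there is $z_N$ at which $\mathsf H(R)$ holds with $R\ge|\eps|N/4$.
\end{proposition}

\begin{proof}
We first show that, for small $|\eps|$, $\mathsf H(R)$ implies \eqref{eq:Ha} and \eqref{eq:Hb} with strict inequalities for some $R'\in[r_0,2R]$. Consider any sequence with $\eps\to0$ and any scales $r\le2R$.

If $r\to\infty$, the sequence with unit $r/2$ is good by Theorem~\ref{t:ind}. Lemma~\ref{l:free} gives $d_r=\varpi(mr)+o(1)$. Proposition~\ref{p:soup} bounds the loop mass in \eqref{eq:Hb} by an absolute constant. Locally uniform convergence does the same for $G(0,x)/g_r$ when $|x|/r\ge1$ is bounded.

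Suppose that $|x|/r\to\infty$. If $R/r\to\infty$, then $G(0,x)=o(g_r)$ by \eqref{eq:Hb} at larger scales. Otherwise $m>0$, and the local limit of $G(0,x+r\,\cdot)/g_r$ is a bounded solution on $\R^3$, hence zero.

If $r$ stays bounded, the vacuum converges to a solution of the free lattice identities. As in Lemma~\ref{l:free}, it is the Gaussian functional of a simple random walk with mass $m\ge0$. The same conclusions follow, now with $|d_r-\varpi(mr)|\le\theta/100+o(1)$ for $r\ge r_0$. For distant $x$ and bounded $R$, use $\lim z<\frac16$ and $\mathfrak n(\omega)\le|\omega|/2$.

Take $Y$ larger than twice these absolute constants. Choose $R'\in\{R/4,R/2,R,2R\}$ with $\varpi(mR')\in[0.15\theta,0.4\theta]$. Since $z\ge z_0$, we have $R'\ge r_0$. This proves the implication.

Now fix $\eps$ and a large $N$. Consider the set of $z$ at which $\mathsf H(R)$ holds for some $R\le|\eps|N/4$. It contains $z_0$, by comparison with the killed simple random walk. It is compact, because \eqref{eq:Hb} gives $Z(\T)\ge e^{-YN^3}$. Let $z_N$ be its maximum. The strict inequalities for $R'$ persist slightly beyond $z_N$, so $R'>|\eps|N/4$.
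\end{proof}

\section{The anomalous dimension}\label{s:main}

We work at $z_N$ and consider the scales $r=r_1M^j$ with $|\eps|^{-1}\le r\le|\eps|R$. Any sequence of such scales with $\eps\to0$ is good and has $m=0$. Summing the increments in Lemma~\ref{l:eom} downwards from the largest scale gives
\begin{equation}\label{eq:mass}
r^2|m_r|\le C|\eps| .
\end{equation}

\subsection{The loss of flux over one scale}

Fix a smooth radial $\chi$ with $\one_{B(1)}\le\chi\le\one_{B(2)}$. Let $v_r$ be the second moment of $k_r*k_r$, and put
\[
u_r=\big((|x|^2-v_r)\chi(x/100r)\big)*k_r*k_r,\qquad a_r=-\sum_xG(0,x)\,\Delta^2u_r(x).
\]
Near the origin $u_r=|x|^2$. Since $-\int\Delta^2u/(4\pi|x|)=\Delta u(0)$, Lemma~\ref{l:free} gives $c\,rg_r\le a_r\le C\,rg_r$.

\begin{proposition}\label{p:flux}
For small $|\eps|$, we have $a_{Mr}/a_r=1-\eps b_r$ with $c\le b_r\le C$.
\end{proposition}

\begin{proof}
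We have $u_{Mr}-u_r=\Phi*k_r*k_r$, where
\[
\Phi=\big((|x|^2-v_{Mr})\chi(x/100Mr)\big)*f_{Mr}*f_{Mr}-(|x|^2-v_r)\chi(x/100r).
\]
For $|x|\le98Mr$, this equals $(|x|^2-v_r)(1-\chi(x/100r))$. Hence $\Phi$ is nonnegative, is supported in $\{100r\le|x|\le202Mr\}$, and is at least $r^2$ for $200r\le|x|\le400r$. Also,
\begin{equation}\label{eq:diff}
a_r-a_{Mr}=\sum_x\Phi(x)\,\Delta^2(G*k_r*k_r)(x).
\end{equation}

Let $x$ be in the support of $\Phi$, and let $\overline E$ be the conjugate of $E_r$ translated to $x$. Let $V=\sum z^{|\sigma|}\tau^\sigma$, summed over the cycles of diameter at least $r$ that meet $B(300Mr)$.

If $O$ is an operator of scale $r$ at $x$, then $\av{\cdot\,Oe^{-\eps V}}$ is a state of scale $r$ at the origin, of norm at most $C\|O\|_r$. By \eqref{eq:eom}, the state $\av{E_r\,\cdot\,e^{-\eps V}}$ at $x$ has norm $O(\eps)$. A second use of \eqref{eq:eom} gives $\av{E_r\overline Ee^{-\eps V}}=O(\eps^2)$. Therefore
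\[
\av{E_r\overline E}=\eps\av{E_r\overline EV}+O(\eps^2).
\]
By \eqref{eq:eom} and \eqref{eq:mass}, omitting the masses changes both sides by $O(\eps^2)$. Inserting this into \eqref{eq:diff}, we get
\[
\frac{a_r-a_{Mr}}{rh_r^2}=\eps\sum_\sigma\nu(\sigma)\,t(\sigma)+O(\eps^2),\qquad t(\sigma)=\frac{G_\sigma\big(\Delta k_r,\Delta(\Phi*k_r)\big)}{rh_r^2}.
\]
Both $t$ and the total weight of the cycles in $V$ are bounded. This proves the upper bound. For the lower bound, it suffices to show that the sum has a positive limit along every sequence with $\eps\to0$.

For the cycles retained in Proposition~\ref{p:beur}, $t(\sigma)\to\G_F(\Delta k,\Delta v)$. Here $k$ and $v$ are the rescaled limits of $k_r$ and $\Phi*k_r$, which are smooth, nonnegative, and disjointly supported. Let $Hv(x)$ be the expected value of $v$ at the point where Brownian motion from $x$ hits $F$, counted as zero if there is no hit. Then $\G_F(-\Delta v)=a(v-Hv)$, so
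\begin{equation}\label{eq:exc}
\lim t(\sigma)=a\int Hv\,\Delta k\ \ge0,
\end{equation}
because $Hv$ is subharmonic off the support of $v$. The discarded weight is arbitrarily small, so the negative part of the sum vanishes in the limit.

Apply (K) at a larger scale and use translation invariance. The cycles with diameter between $1000r$ and $Cr$, and with a rightmost point in $B(r/4)$, then have weight bounded below. At least half of this weight is retained in Proposition~\ref{p:beur}. For any sequence of such cycles, the boundary of the unbounded component of $\R^3\setminus F$ is connected. It contains a point $x_0$ with $k(x_0)>0$, and a point $y_0$ at distance $300$ from $x_0$, where $v(y_0)>0$.

Both points are regular. Hence $Hv$ is positive in the unbounded component and tends to zero at $x_0$. It cannot be harmonic near $x_0$, so the inequality \eqref{eq:exc} is strict. As this holds for every such sequence, $t$ is bounded below on a family of cycles of weight bounded below.
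\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Fix a small $\eps\neq0$. Let $z_*$ be a subsequential limit of $z_N$. For large $x\in\Z^3$, choose $r=r_1M^j$ with $r\le|x|<Mr$. Let $A$ be a closed wall of cubes around the origin, at distance about $10|x|$. By \eqref{eq:Hb}, Proposition~\ref{p:soup} and locally uniform convergence,
\[
c\,g_r\le G_A(0,x)\le G(0,x)\le Y g_r
\]
for all large $N$. By Proposition~\ref{p:flux}, $\log(rg_r)$ differs by a bounded amount, depending only on $\lambda$, from a number between $-c\eps\log r$ and $-C\eps\log r$.

By Fatou's lemma, the upper bound for $G(0,x)$ passes to $G_{\lambda,z_*}(x)$ on $\Z^3$. In the same way, \eqref{eq:Hb} shows that $G_{\lambda,z_*}$ is finite everywhere.

The walks inside the wall are the same on the torus and on $\Z^3$. Their generating function is rational, has nonnegative coefficients, and is finite at $z_*$. It is therefore continuous at $z_*$, and the lower bound passes to $G_{\lambda,z_*}(x)$ as well. Thus the asserted estimate holds at $z_*$.

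Finally, the lower bound gives $\sum_xG_{\lambda,z_*}(x)=\infty$. For $z<z_*$, the bound $G_{\lambda,z}(x)\le(z/z_*)^{|x|}G_{\lambda,z_*}(x)$ is summable. Hence $z_*=z_c(\lambda)$.\qed

\begin{thebibliography}{99}
\bibitem{AL} M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} \textbf{40} (1987).
\bibitem{BT} R. Balian and G. Toulouse. Critical exponents for transitions with $n=-2$ components of the order parameter. \emph{Phys. Rev. Lett.} \textbf{30} (1973).
\bibitem{C} G. Cai. The Brownian loop-catcher. arXiv:2607.18070.
\bibitem{CLS} G. Cai, X. Li and D. Shiraishi. Characterization and scaling limit of three-dimensional loop-erased random walk and random-walk loop-catchers. arXiv:2610.12047.
\bibitem{F} M. E. Fisher. Classical, $n$-component spin systems or fields with negative even integral $n$. \emph{Phys. Rev. Lett.} \textbf{30} (1973).
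\bibitem{GMR} A. Giuliani, V. Mastropietro and S. Rychkov. Gentle introduction to rigorous Renormalization Group: a worked fermionic example. arXiv:2008.04361.
\bibitem{H} T. Helmuth. Loop-weighted walk. \emph{Ann. Inst. H. Poincar\'e D} \textbf{3} (2016). arXiv:1410.3119.
\bibitem{HS} T. Helmuth and A. Shapira. Loop-erased random walk as a spin system observable. arXiv:2003.10928.
\bibitem{K} G. Kozma. The scaling limit of loop-erased random walk in three dimensions. \emph{Acta Math.} \textbf{199} (2007).
\bibitem{L} G. F. Lawler. Hausdorff dimension of cut points for Brownian motion. \emph{Electron. J. Probab.} \textbf{1} (1996).
\bibitem{LSW} M. Lohmann, G. Slade and B. C. Wallace. Critical two-point function for long-range $O(n)$ models below the upper critical dimension. arXiv:1705.08540.
\bibitem{RaT} J. Rauch and M. Taylor. Potential and scattering theory on wildly perturbed domains. \emph{J. Funct. Anal.} \textbf{18} (1975).
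\bibitem{RT} S. Rychkov and Z. M. Tan. The $\epsilon$-expansion from conformal field theory. \emph{J. Phys. A} \textbf{48} (2015).
\bibitem{SS} A. Sapozhnikov and D. Shiraishi. On Brownian motion, simple paths, and loops. \emph{Probab. Theory Related Fields} \textbf{172} (2018). arXiv:1512.04864.
\bibitem{SSo} A. D. Scott and A. D. Sokal. The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma. \emph{J. Stat. Phys.} \textbf{118} (2005).
\bibitem{Sl} G. Slade. Critical exponents for long-range $O(n)$ models below the upper critical dimension. arXiv:1611.06169.
\bibitem{V} G. X. Viennot. Heaps of pieces, I: basic definitions and combinatorial lemmas. \emph{Lecture Notes in Math.} \textbf{1234} (1986).
\bibitem{WiF} K. J. Wiese and A. A. Fedorenko. Field theories for loop-erased random walks. arXiv:1802.08830.
\bibitem{WF} K. G. Wilson and M. E. Fisher. Critical exponents in 3.99 dimensions. \emph{Phys. Rev. Lett.} \textbf{28} (1972).
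\end{thebibliography}
\end{document}
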